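\documentclass[12pt]{amsart}
\usepackage{geometry, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\leq{\leqslant} \def\geq{\geqslant}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[$L^1$ means of Liouville and M\"obius sums]{A near-optimal lower bound for the $L^1$ means of the Liouville and M\"obius exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the exponential sum of length $X$ formed with the Liouville or the M\"obius function has $L^1$ norm at least $\sqrt{X}\exp(-C\sqrt{\log X\log\log X})$. The trivial upper bound is $\sqrt X$, and the best lower bound in the literature for all $X$ has exponent $1/4$. A bound of the same quality holds in almost all intervals, which may be much shorter than any power of $X$.

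The proof combines the recently obtained zero-free half-plane for Dirichlet $L$-functions with an inverse theorem for sparse sets of frequencies whose dilates by primes overlap heavily.
\end{abstract}

\maketitle

\section{Introduction}

For a sequence $a(n)$ put
\[
I_a(x,H):=\int_0^1\Big|\sum_{x<n\leq x+H}a(n)e(n\alpha)\Big|\,d\alpha,\qquad I_a(X):=I_a(0,X).
\]
If $a$ takes the values $0,\pm1$ and its support has positive density, then $\log X\ll I_a(X)\leq\sqrt X$. The lower bound is Littlewood's conjecture, proved in \cite{Konyagin, MPS}, and the upper bound comes from Parseval's identity.

For the Liouville function $\lambda$ and the M\"obius function $\mu$ the upper bound should give the true order. After work of Balog and Perelli \cite{BalogPerelli} and of Balog and Ruzsa \cite{BalogRuzsa}, Pandey and Radziwi\l\l{} \cite{PR1} proved that $I_a(X)\gg_\varepsilon X^{1/4-\varepsilon}$ for both functions. For $\lambda$, Li, Sun and Wang \cite{LSW} removed the $\varepsilon$, and Krause, Li, Sun and Wang \cite{KLSW} reached $X^{1/3-\varepsilon}$ along a sequence of $X$.

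We obtain the exponent $1/2$ for every $X$, with a loss far smaller than $X^{\varepsilon}$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for $a\in\{\lambda,\mu\}$ and all large $X$,
\[
\int_0^1\Big|\sum_{n\leq X}a(n)e(n\alpha)\Big|\,d\alpha\geq\sqrt X\exp\big(-C\sqrt{\log X\log\log X}\,\big).
\]
\end{theorem}

The proof has one deep input, the main theorem of the preprint \cite{OpenAI}, which we use as a black box:
\begin{equation}\label{eq:Z}
\text{no Dirichlet $L$-function, including $\zeta(s)$, vanishes in $\Re s>7/8$.}
\end{equation}

We test our sum against $T(\alpha)=\sum\lambda(n)\nu(n)e(n\alpha)$, where $\nu\geq0$ selects integers with prime factors in a sequence of ranges. The task is to show that large values carry little of the $L^2$ mass of $T$. By multiplicativity, $-T(\alpha)$ is a sum over primes $p$ of shorter sums of the same kind, evaluated at $p\alpha$. If the large values come from a few terms, then the shorter sums have values that are even larger for their length, and we iterate. If they come from many terms, an inverse theorem shows that the frequencies involved fill a substantial part of a family of dilation-invariant sets. On those sets Dirichlet characters diagonalize the sum over $p$, and \eqref{eq:Z} gives a contradiction.

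The argument yields the following stronger statement.

\begin{theorem}\label{thm:extended}
There are absolute constants $C,c>0$ with the following property. Let $a\in\{\lambda,\mu\}$, let $X$ be large, let $H\leq X$, and suppose that
\[
C\sqrt{\log X\log\log X}\leq\Delta\leq\tfrac12\log H.
\]
Then $I_a(x,H)\geq\sqrt H e^{-\Delta}$ for all $x\in[X,2X]$ outside a set of measure at most $X\exp(-c\Delta^2/\log X)$.
\end{theorem}

A loss as small as the one in Theorem \ref{thm:main} requires more than Siegel's theorem on real zeros. Indeed, let $\chi$ be a real primitive character of conductor $q>1$, take $X=q^{20}$, and write $\lambda=g*\chi$. Then $|g|\leq1*\chi$. The terms $g(d)$ with $d\leq q^4$ contribute $O(q^5)$ to $I_\lambda(X)$. The other terms give coefficients $r(n)$ bounded by the ternary divisor function, with
\[
\sum_{n\leq X}|r(n)|\leq X\sum_{q^4<d\leq X}\frac{(1*\chi)(d)}{d}\ll X\big(L(1,\chi)\log X+q^{-1}\big).
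\]
Since $\sum|r|^2\leq(\sum|r|)^{1/2}(\sum|r|^3)^{1/2}$, it follows that
\[
I_\lambda(X)\ll q^5+\sqrt X\,\big(L(1,\chi)+q^{-1}\big)^{1/4}(\log X)^{O(1)}.
\]
So Theorem \ref{thm:main} itself implies $L(1,\chi)\gg\exp(-C'\sqrt{\log q\log\log q})$.

We do not reach the conjectured bound $I_a(X)\gg\sqrt X$. To detect values exceeding $\sqrt Xe^{\Delta}$, the inverse theorem uses primes of size $P=e^{O(\Delta)}$ and walks of length about $\log X/\log P$. Each step costs a power of $\log X$, and the total cost must stay below a small power of $P$. This forces $\Delta^2\gg\log X\log\log X$.

Several ingredients have precedents. A bilinear test function is used in \cite{KLSW}, and increasing ranges of primes come from Matom\"aki and Radziwi\l\l{} \cite{MR}. Counting walks among frequencies related by primes is the method of Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT} for Fourier uniformity. Walsh \cite{Walsh} developed it and met the same threshold $\exp(C\sqrt{\log X\log\log X})$. In those papers an interval carries essentially one frequency, whereas here almost $H$ frequencies may be present. Our transport of congruence information along walks was suggested by the work of Rudolph \cite{Rudolph} and Host \cite{Host}, and we extract rational numbers from it by the principle behind Gallagher's larger sieve \cite{Gallagher}.

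Among related results, Vaughan \cite{Vaughan} proved $I_\Lambda(X)\gg\sqrt X$ for the von Mangoldt function. Sun \cite{Sun} and Doyle \cite{Doyle} proved $I_\mu(x,H)\gg H^{1/6}$ when $H$ exceeds a suitable power of $x$. Multiplicative functions with very small $L^1$ norm are studied in \cite{PR2, BK}.

\subsection{Notation}
Throughout, $X$ is large, $\LL:=\log X$, $\kappa:=10^{-3}$, $e(t):=e^{2\pi it}$ and $\mathbb T:=\mathbb R/\mathbb Z$. The letters $p,\ell$ denote primes, and $p\sim P$ means $P<p\leq2P$. We write $|F|$ for measure or cardinality, and $\|\cdot\|$ for the $L^2$ norm. A pair $(P,B)$ is \emph{$c$-admissible} if
\[
2\leq P\leq X^{1/10},\qquad B\geq\LL,\qquad \LL\log B\leq c(\log P)^2.
\]
This implies $\LL=P^{o(1)}$ and $B\leq P^{c/10}$.

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:extended}}

To deduce Theorem \ref{thm:main}, apply Theorem \ref{thm:extended} with $X/3$ in place of both $X$ and $H$, and with the smallest permitted $\Delta$. This gives an interval $(x,x+H]\subset[1,X]$ on which the lower bound holds. Convolution with a Dirichlet kernel gives $I_a(x,H)\ll\LL\, I_a(X)$, and Theorem \ref{thm:main} follows.

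We use \eqref{eq:Z} through the following estimates. For every character $\chi$ modulo $q$ and every real $t$,
\begin{equation}\label{eq:primes}
\sum_{p\sim P}\chi(p)p^{-it}=\one_{\chi=\chi_0}\int_P^{2P}\frac{u^{-it}\,du}{\log u}+O\big(P^{9/10}\log^2(qP(2+|t|))\big).
\end{equation}
This follows from the truncated Perron formula and partial summation, because the function $-\frac{L'}{L}(s+it,\chi)-\one_{\chi=\chi_0}/(s+it-1)$ is holomorphic and $O(\log(q(2+|t+\Im s|)))$ in $\Re s\geq9/10$. Also
\begin{equation}\label{eq:liouville}
\sum_{n\leq y}\lambda(n)\ll y^{9/10},\qquad \sup_\alpha\Big|\sum_{n\leq y}\lambda(n)e(n\alpha)\Big|\ll y^{0.94}.
\end{equation}
The first bound is a classical consequence of \eqref{eq:Z}. For the second, Baker and Harman \cite{BakerHarman} show that if no Dirichlet $L$-function vanishes in $\Re s>\theta$, where $3/5\leq\theta<1$, then $\sum_{n\leq y}\mu(n)e(n\alpha)\ll_\varepsilon y^{(1+\theta)/2+\varepsilon}$ uniformly in $\alpha$. One passes to $\lambda$ through $\lambda(n)=\sum_{k^2\mid n}\mu(n/k^2)$.

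It is convenient to move the interval and the frequency together. Let $\ZZ=(0,\infty)\times\mathbb T$, with measure $dx\,d\alpha$. For $z=(x,\alpha)$ put
\[
pz:=(x/p,\,p\alpha),\qquad \UU f(z)=\UU_Pf(z):=\sum_{p\sim P}f(pz).
\]
The map $z\mapsto pz$ is $p$-to-one and preserves area locally. The \emph{fibres} of a subset of $\ZZ$ are its sections with $x$ fixed. A function on $\ZZ$ is \emph{$N$-simple} if $(0,\infty)$ and $\mathbb T$ can each be cut into at most $N$ intervals, possibly single points, so that the function is constant on each product. A set is $N$-simple if its indicator function is.

Next let $\WW=(0,\infty)\times(\mathbb Q/\mathbb Z)\times\mathbb R$, with the product of $dx/x$, counting measure and $d\tau$. For $w=(x,\xi,\tau)$ put
\[
\pi(w):=(x,\,\xi+\tau/x)\in\ZZ,\qquad pw:=(x/p,\,p\xi,\,\tau).
\]
Then $\pi$ preserves measure locally, and $\pi(pw)=p\,\pi(w)$. The \emph{orbit} $(q,\tau)$ consists of all $(x,\xi,\tau)$ in which $\xi$ has exact denominator $q$. A prime $p\nmid q$ acts on it as a measure-preserving bijection. For a measurable family $\OO$ of orbits, let $\OO_q=\{\tau:(q,\tau)\in\OO\}$ and
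\[
\operatorname{size}(\OO):=\sum_q\varphi(q)|\OO_q|.
\]
Let $M_\OO(z)$ be the number of points of $\pi^{-1}(z)$ that lie on orbits of $\OO$.

Our first proposition is the inverse theorem. It does not involve $\lambda$.

\begin{proposition}\label{prop:A}
There are absolute constants $c_1,A>0$ such that the following holds. Let $(P,B)$ be $c_1$-admissible and $1\leq Y\leq X$. Let $F\subset[Y,2Y]\times\mathbb T$ be $X^4$-simple, with $|F|\geq X^{-4}$ and with all fibres of measure at most $P^{-10}$. Let $K\geq P^\kappa$ be an integer and $E\subset\ZZ$ a measurable set such that
\[
\UU\one_E\geq K\ \text{ on }F,\qquad |E|\leq B(K/P)^2|F|.
\]
Then there is a family $\OO$ of orbits with $q,|\tau|\leq X^A$ such that
\[
\operatorname{size}(\OO)\leq P^\kappa|F|,\qquad\int_FM_\OO\geq P^{-\kappa}|F|.
\]
\end{proposition}

The second proposition uses the first to move large values to a shorter sum. Given $0<\delta\leq1/2$, put
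\[
\EE(f,Y,V):=\frac1{\delta Y^2}\int_Y^{2Y}\!\!\int_0^1|f|^2\,\one_{|f|>V}\,d\alpha\,dx.
\]

\begin{proposition}\label{prop:B}
There is an absolute constant $c_2>0$ such that the following holds. Let $(P,B)$ be $c_2$-admissible. Let $\mathcal D$ be a finite set of positive integers and $\nu(n)=\#\{d\in\mathcal D:d\mid n\}$. Assume that $\nu(n)\leq P^{1/3}$ for $n\leq3X$, and that $\sum_{n\leq y}\nu(n)^2\leq y$ for all $y>0$. Put
\begin{equation}\label{eq:f}
f(x,\alpha)=\sum_{x<n\leq(1+\delta)x}\lambda(n)\nu(n)e(n\alpha).
\end{equation}
Suppose that $X^{0.505}P\max\mathcal D\leq Y\leq X$, that $h:=\delta Y\geq1$, and that $V\geq P^6\sqrt h$. Then
\[
\EE(\UU f,Y,V)\leq\LL^{8}\max_{Y'\in\{Y/P,\,Y/(2P)\}}\EE(f,Y',VP^{-2\kappa})+B^{-1}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:extended}]
Put $\delta=H/(2X)$, $\rho=0.005$ and $D=\min(H^{0.6},X^{0.49})$. Choose $P_1\in[e^{\Delta/60},e^{\Delta/20}]$ and $J\ll\log\LL$ so that, with
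\[
P_{i+1}=P_i^{1+\rho},\qquad D_i=P_1\cdots P_{i-1},
\]
we have $D_{J+1}=D$. This is possible because $\log D\geq\Delta/20$ and consecutive values of $\sum_{0\leq k<J}(1+\rho)^k$ have ratio at most $3$. Note that $P_i=P_1D_i^\rho\leq X^{1/10}$ for $i\leq J+1$.

Let $\mathcal P_i$ be the set of primes in those blocks $(P,2P]\subset(P_i,P_{i+1}]$ for which $P$ is a power of $2$. Then $\sigma_i:=\sum_{p\in\mathcal P_i}1/p$ lies in $[\rho/2,\rho]$. Let $\mathcal D_i$ be the set of products $p_i\cdots p_J$ with $p_k\in\mathcal P_k$, so that $\mathcal D_{J+1}=\{1\}$. Let $\nu_i$ and $T_i$ be the corresponding weight and sum \eqref{eq:f}. We have $\nu_i(n)\leq\LL^J=P_1^{o(1)}$ for $n\leq3X$, and
\[
\sum_{n\leq y}\nu_i(n)^2\leq y\prod_{i\leq k\leq J}(\sigma_k+\sigma_k^2)\leq y,\qquad T_i(z)=-\sum_{p\in\mathcal P_i}T_{i+1}(pz).
\]

Let $\mathcal Y_i$ be the set of numbers $2^{-k}X$ in $[X/D_i^{1+\rho},X/D_i]$, and put
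\[
V_i=\sqrt He^{\Delta/2}D_i^{-3\kappa},\qquad \EE_i=\max_{Y\in\mathcal Y_i}\EE(T_i,Y,V_i),\qquad B_i=\exp\Big(\frac{c_2(\log P_i)^2}{\LL}\Big).
\]
By taking $C$ large we may assume that $B_1$ exceeds any fixed power of $\LL$.

Let $i\leq J$, let $Y\in\mathcal Y_i$, and let $(P,2P]$ be a block of $\mathcal P_i$. Then $Y/P$ and $Y/(2P)$ lie in $\mathcal Y_{i+1}$, and $1\leq\delta Y\leq H/D_i$. Moreover
\[
\frac{Y}{P\max\mathcal D_{i+1}}\geq\frac X{D^{1+\rho}}\geq X^{0.505},\qquad
\frac{V_i}{\sqrt{\delta Y}}\geq P_1^{10}D_i^{0.49}\geq P_i^{10}\geq\LL P^6.
\]
So Proposition \ref{prop:B} applies to $T_{i+1}$ with $V=V_i/\LL$ and $B=B_i$, and we have $VP^{-2\kappa}\geq V_{i+1}$. There are at most $\LL$ blocks, so at each point one of them has $|\UU_PT_{i+1}|\geq|T_i|/\LL$. Therefore
\begin{equation}\label{eq:rec}
\EE_i\leq\LL^{11}\EE_{i+1}+\LL^3B_i^{-1}.
\end{equation}

For $x\leq2X/D$, the trivial bound and \eqref{eq:liouville} give
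\[
T_{J+1}\ll\min\big(H/D,\,(X/D)^{0.94}\big).
\]
If $D=H^{0.6}$, this is $O(H^{0.4})$. If $D=X^{0.49}$, the geometric mean of the two bounds is at most $\sqrt HX^{-0.005}$. In both cases $T_{J+1}=o(V_{J+1})$, so $\EE_{J+1}=0$. Since $B_{i+1}\geq B_i^{1+\rho}\geq\LL^{12}B_i$, iterating \eqref{eq:rec} gives $\EE_1\leq B_1^{-1/2}$. Thus, for $x\in[X,2X]$ outside a set of measure $XB_1^{-1/4}$,
\begin{equation}\label{eq:peak}
\int_0^1|T_1(x,\alpha)|^2\,\one_{|T_1|>V_1}\,d\alpha\leq HB_1^{-1/4}.
\end{equation}

Now let $S(\alpha)=\sum_{x<n\leq x+H}a(n)e(n\alpha)$. As $H/2\leq\delta x\leq H$, for either choice of $a$ we have
\[
\int_0^1S(\alpha)\overline{T_1(x,\alpha)}\,d\alpha\geq\sum_{x<n\leq(1+\delta)x}\mu^2(n)\nu_1(n).
\]
Each $d\in\mathcal D_1$ is squarefree and at most $H^{0.61}$. The number of its multiples in this interval that have no factor $p^2$ with $p\leq H^{0.1}$ is at least
\[
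\frac{\delta x}d\Big(1-\sum_p\frac1{p^2}-\frac J{P_1}\Big)-O(H^{0.1})\geq\frac H{4d}.
\]
By Markov's inequality, outside a set of $x$ of measure $O(XH^{-0.05})$, at most $H^{0.95}$ integers of $(x,x+H]$ have a factor $p^2$ with $p>H^{0.1}$. We have $\nu_1\leq H^{o(1)}$ and $\sum_{d\in\mathcal D_1}1/d\geq(\rho/2)^J$. So for these $x$ the correlation is at least $H\LL^{-C_1}$, with $C_1$ absolute. Together with \eqref{eq:peak} and the Cauchy--Schwarz inequality, this gives
\[
H\LL^{-C_1}\leq V_1I_a(x,H)+2HB_1^{-1/8}.
\]
Hence $I_a(x,H)\geq\sqrt He^{-\Delta}$. The two exceptional sets have total measure at most $X\exp(-c\Delta^2/\LL)$ for a suitable $c>0$.
\end{proof}

\section{Proof of Proposition \ref{prop:A}}

For a function $g$ on $\ZZ$ put $g_p(y)=\sum_{pz=y}g(z)$. Then $\int g_p=\int g$, and the adjoint of $\UU$ is $\UU^*g=\sum_{p\sim P}g_p$. We begin with a large sieve inequality. In both lemmas of this section, $P$ belongs to an admissible pair.

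\begin{lemma}\label{le:sieve}
Suppose that each fibre of $\Sigma\subset\ZZ$ is a union of at most $X^{10}$ arcs and has measure at most $1/P$. If $g\in L^2(\ZZ)$ vanishes outside $\Sigma$, then
\[
\sum_{p\sim P}\|g_p\|^2\ll\LL P\|g\|^2,\qquad\|\UU^*g\|^2\ll\LL P^2\|g\|^2.
\]
\end{lemma}

\begin{proof}
The second bound follows from the first, and we may assume $g\geq0$. Since
\[
\|g_p\|^2=\sum_{k\bmod p}\iint g(x,\alpha)g(x,\alpha+k/p)\,d\alpha\,dx,
\]
we may fix $x$ and regard $g$ as a function on $\mathbb T$. Let $N=X^{11}$, and let $\psi$ be the tent function on $[-1/N,1/N]$ with $\int\psi^2=1$. Put $G=(g^2*\psi^2)^{1/2}$, so that $\|G\|=\|g\|$. The inequalities of Cauchy--Schwarz and Minkowski give, for every $\beta$,
\[
\int g(\alpha)g(\alpha+\beta)\,d\alpha\leq\int G(\alpha)G(\alpha+\beta)\,d\alpha,\qquad\|G(\cdot+\beta)-G\|\ll N|\beta|\,\|g\|.
\]
The second of these implies $\sum n^2|\widehat G(n)|^2\ll N^2\|g\|^2$. The support of $G$ has measure $O(1/P)$, so $|\widehat G(0)|^2\ll\|g\|^2/P$. An integer $n\neq0$ has $O(\LL+n^2/N^2)$ prime factors. The sum to be estimated is therefore at most
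\[
\sum_{p\sim P}p\sum_{p\mid n}|\widehat G(n)|^2\ll\LL P\|g\|^2.\qedhere
\]
\end{proof}

For a function $g$ on $\WW$ and a point $w=(x,\xi,\tau)$ of the orbit $(q,\tau)$, put
\[
\VV g(w)=\sum_{\substack{p\sim P\\p\nmid q}}g(pw),\qquad
\MM g(w)=\frac1{\varphi(q)}\sum_{\substack{k\bmod q\\(k,q)=1}}\int_P^{2P}g\Big(\frac xu,\frac kq,\tau\Big)\frac{du}{\log u}.
\]

\begin{lemma}\label{le:mix}
Let $A'\geq1$, and let $g$ be supported where $q,|\tau|\leq X^{A'}$ and $1/X\leq x\leq2X$. Suppose that each function $x\mapsto g(x,\xi,\tau)$ has total variation at most $X^{A'}$ on $(0,\infty)$. Then
\[
\|\VV g-\MM g\|\ll_{A'}P^{10/11}\|g\|+X^{-10}.
\]
\end{lemma}

\begin{proof}
An orbit is a copy of the group $(0,\infty)\times(\mathbb Z/q\mathbb Z)^\times$, and both operators are convolutions on it. Their multipliers at the character $x^{it}\chi(k)$ are the left side and the main term of \eqref{eq:primes}. For $|t|\leq X^{5A'+30}$ these differ by $O_{A'}(P^{10/11})$. The Mellin transform of each function $x\mapsto g(x,\xi,\tau)$ is $O(X^{A'}/|t|)$, and the relevant pairs $(\xi,\tau)$ have measure $O(X^{3A'})$. So larger $|t|$ contribute $O(P^2X^{-30})$ to the squared norm. Plancherel's theorem completes the proof.
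\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
All primes $p,p',\ell,\ell'$ in this proof lie in $(P,2P]$. Note that $K\leq P$. Put
\[
\eta=\frac\kappa{200},\qquad m=\Big\lceil\frac{20\LL}{\log P}\Big\rceil,\qquad j=\Big\lceil\frac{200\LL}{\eta\log P}\Big\rceil.
\]
Constants implied in exponents are absolute. We take $c_1$ so small that every factor $B^{O(j)}$ below is at most $P^{\eta/4}$. Since $m\leq j\leq\LL\leq B$, such a factor absorbs $2^j$ and $j!$.

\medskip\noindent\emph{Step 1: there are many walks.}
Put $b_p=(\one_F)_p$ and $b=\sum_pb_p$. Thus $b(y)$ counts the pairs $(z,p)$ with $z\in F$ and $pz=y$, and $\int b\leq P|F|$. Lemma \ref{le:sieve} bounds both
\[
\sum_p\int_Fb(pz)\,dz=\|b\|^2\qquad\text{and}\qquad\sum_p\int_Fb_p(pz)\,dz=\sum_p\|b_p\|^2.
\]
It follows that, for $s>0$,
\begin{equation}\label{eq:markov}
\sum_p\big|\{z\in F:\ b(pz)>sP\ \text{ or }\ b_p(pz)>s\}\big|\ll\LL P|F|/s.
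\end{equation}
Call $(z,p)$ an \emph{edge} if $z\in F$, if $p$ is one of the $K$ smallest primes with $pz\in E$, and if $b_p(pz)\leq B^2P/K$. By \eqref{eq:markov} the edges have total measure at least $K|F|/2$.

A \emph{chain} of length $k$ consists of points $z_0,\dots,z_k\in\ZZ$ and primes $p_i,p_i'$ with
\[
p_iz_{i-1}=p_i'z_i\qquad(1\leq i\leq k).
\]
We measure a set of chains by integrating over $z_0$ the number of its members that start at $z_0$. Because our maps preserve area locally, using any other $z_i$ gives the same measure. A \emph{walk} is a chain in which all the pairs $(z_{i-1},p_i)$ and $(z_i,p_i')$ are edges. In a walk, once $z_{i-1}$ is given,
\begin{equation}\label{eq:choices}
\text{$p_i$, $p_i'$, $z_i$ can be chosen in turn in at most $K$, $P$, $B^2P/K$ ways.}
\end{equation}
The same is true of the reversed walk.

Let $\mathcal Bg(y)$ be the sum of $g(z)$ over the edges $(z,p)$ with $pz=y$. The function $\mathcal B\one_F$ is supported on $E$, so
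\[
\|\mathcal B\one_F\|^2\geq\frac{(K|F|/2)^2}{|E|}\geq\frac{P^2|F|}{4B}.
\]
By the spectral theorem and Jensen's inequality, the walks of length $k$ have measure
\begin{equation}\label{eq:walks}
\langle(\mathcal B^*\mathcal B)^k\one_F,\one_F\rangle\geq\Big(\frac{P^2}{4B}\Big)^k|F|.
\end{equation}

\medskip\noindent\emph{Step 2: partners.}
If $\omega=(z_0,\dots,z_m)$ is a chain, then $\ell\omega=(\ell z_0,\dots,\ell z_m)$ is a chain with the same primes. A \emph{partner} of $(\omega,\ell)$ is a pair $(\omega',\ell')$ with $\ell'\omega'=\ell\omega$, where $\omega'$ is a chain with the same primes as $\omega$ and with both ends in $F$, and $\ell'$ is not one of those primes. Put
\[
G(\omega)=\{\ell:\ (\omega,\ell)\text{ has at least }P^{1-\eta}\text{ partners}\}.
\]

Write $z_i=(x_i,\alpha_i)$ with $0\leq\alpha_i<1$. Then $p_i\alpha_{i-1}=p_i'\alpha_i+k_i$ with integers $|k_i|\leq2P$. Solving this recurrence gives
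\[
\alpha_m=r\alpha_0+t,\qquad r=\prod_{i\leq m}p_i/p_i',
\]
where $t$ depends only on the primes and the $k_i$. With $Q=\prod p_i'$, the numbers $Q$, $Qr$ and $Qt$ are integers of size $X^{O(1)}$.

For $z=(x,\alpha)$ with $0\leq\alpha<1$, the solutions of $\ell'z'=\ell z$ are
\[
z[\ell,\ell',u]:=\Big(\frac{x\ell'}\ell,\ \frac{\ell\alpha-u}{\ell'}\Big),\qquad u\bmod\ell'.
\]
The points $z_i[\ell,\ell',u_i]$ form a chain with the primes of $\omega$ exactly when
\[
p_iu_{i-1}\equiv p_i'u_i+\ell k_i\pmod{\ell'}\qquad\text{for all }i.
\]
If $\ell'$ is not one of those primes, any one $u_i$ therefore determines the others, whatever the length of the chain. In particular
\begin{equation}\label{eq:transport}
u_m\equiv ru_0+\ell t\pmod{\ell'}.
\end{equation}

Define the \emph{profile} of $z$ by $\Pi(z)=\{(\ell,\ell',u):z[\ell,\ell',u]\in F\}$. It is determined by $O(P^3)$ conditions, each $O(X^4)$-simple. So $\Pi$ is $X^5$-simple and takes at most $X^{10}$ values. The set $G(\omega)$ is determined by $\Pi(z_0)$, $\Pi(z_m)$, the primes and the $k_i$. Hence it takes at most $X^{20}(5P)^{3m}\leq X^{90}$ values.

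\medskip\noindent\emph{Step 3: the set $G(\omega)$ is usually large.}
Choose a walk of length $j+m$ at random according to the normalized measure, and let $\omega=(z_j,\dots,z_{j+m})$ be its tail. By \eqref{eq:choices} and \eqref{eq:walks}, some prime is repeated with probability at most $B^{O(j)}/K=o(1)$. We claim that, for each $1\leq i\leq j$,
\begin{equation}\label{eq:claim}
\mathbb P\big(\text{the primes are distinct and }p_i'\notin G(\omega)\big)\leq B^{O(j)}P^{-\eta/2}=o(1).
\end{equation}

For a walk in this event put $\ell=p_i'$ and $\sigma=(z_i,\dots,z_{j+m})$, and let $k=j+m-i$. By the reversed form of \eqref{eq:choices}, each pair $(\sigma,\ell)$ comes from at most $(B^2P^2)^i/K$ walks. The chain $\ell\sigma=(y_0,\dots,y_k)$ starts in $E$ and stays in $\Sigma=\{b>0\}$. The fibres of $\Sigma$ have at most $PX^4$ arcs and measure at most $2P^{-8}$. Chains in $\Sigma$ are counted by powers of the operator $\mathcal C=\one_\Sigma\,\UU\UU^*\one_\Sigma$, whose norm is at most $B^2P^2$ by Lemma \ref{le:sieve}.

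The map $(\sigma,\ell)\mapsto\ell\sigma$ preserves measure locally. Consider those of our pairs that have a given image $(y_0,\dots,y_k)$. Each is determined by its prime $\ell$ and its last point, so there are at most $b(y_k)$ of them. Their tails are distinct partners of one another, so there are also fewer than $P^{1-\eta}$ of them. Their number is thus at most $P^{(1-\eta)/2}\,b(y_k)^{1/2}$. The measure of all our pairs $(\sigma,\ell)$ is therefore at most
\begin{align*}
P^{(1-\eta)/2}\langle\mathcal C^k\sqrt b,\one_E\rangle
&\leq P^{(1-\eta)/2}(B^2P^2)^k(P|F|)^{1/2}|E|^{1/2}\\
&\leq B^{1/2}KP^{-\eta/2}(B^2P^2)^k|F|.
\end{align*}
Multiplying by $(B^2P^2)^i/K$ and dividing by \eqref{eq:walks} proves \eqref{eq:claim}.

By Markov's inequality, with probability $1-o(1)$ at least half of $p_1',\dots,p_j'$ lie in $G(\omega)$. On the other hand, fix a set $G$ of fewer than $P^{1-\eta}$ primes. By \eqref{eq:choices} and \eqref{eq:walks}, the probability that at least half of $p_1',\dots,p_j'$ lie in $G$ is at most $B^{O(j)}P^{-\eta j/2}\leq X^{-99}$. As $G(\omega)$ takes at most $X^{90}$ values, we conclude that $|G(\omega)|\geq P^{1-\eta}$ with probability $1-o(1)$.

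Let $\Omega$ be the set of walks $\omega=(z_0,\dots,z_m)$ with distinct primes and with $|G(\omega)|\geq P^{1-\eta}$. Each is the tail of at most $(B^2P^2)^j$ walks, so $\Omega$ has measure at least $P^{2m-\eta}|F|$. At most $P^{2m+\eta}$ walks of length $m$ start, or end, at any given point.

\medskip\noindent\emph{Step 4: rational numbers.}
The pairs $(\omega,\ell)$ with $\omega\in\Omega$ and $\ell\in G(\omega)$ have measure at least $P^{2m+1-2\eta}|F|$. By \eqref{eq:markov}, at least half of them satisfy
\begin{equation}\label{eq:reg1}
b(\ell z_0),\ b(\ell z_m)\leq P^{1+4\eta}.
\end{equation}
Attaching all partners to these pairs gives a set of quadruples $(\omega,\ell,\omega',\ell')$ of measure at least $\frac12P^{2m+2-3\eta}|F|$. We retain those for which
\begin{equation}\label{eq:reg2}
b_{\ell'}(\ell z_0),\ b_{\ell'}(\ell z_m)\leq P^{9\eta}.
\end{equation}
To count the failures at $z_0$, choose first $(z_0',\ell')$, then $(z_0,\ell)$, and then $\omega$. By \eqref{eq:markov} and \eqref{eq:reg1} their measure is
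\[
\ll\LL P^{1-9\eta}|F|\cdot P^{1+4\eta}\cdot P^{2m+\eta},
\]
which is negligible. The same holds at $z_m$. So the retained quadruples have measure at least $P^{2m+2-4\eta}|F|$.

Let $\mathcal Q(\omega)$ be the set of $(\ell,\ell',u_0,u_m)$ arising from the retained quadruples with first entry $\omega$. The number $b_{\ell'}(\ell z)$ counts the $u$ with $(\ell,\ell',u)\in\Pi(z)$. By \eqref{eq:reg2}, therefore, $\mathcal Q(\omega)$ lies in a set of at most $P^{2+18\eta}$ elements that depends only on $\Pi(z_0)$ and $\Pi(z_m)$. Call $\omega$ \emph{rich} if $|\mathcal Q(\omega)|\geq P^{2-6\eta}$. By averaging, the rich walks have measure at least $P^{2m-23\eta}|F|$. Averaging again, we find $F'\subset F$ with $|F'|\geq P^{-25\eta}|F|$ such that at least $P^{2m-24\eta}$ rich walks start at each point of $F'$.

Fix $z=(x,\alpha)\in F'$. When the primes of a walk are distinct, its slope $r$ determines the set $\{p_i'\}$. So at most $m!\,(B^2P)^m\leq P^{m+\eta}$ rich walks from $z$ have a given slope. Since $X^{-10}P^{m-25\eta}\geq P$, there are at least $P$ rich walks from $z$ with the same final profile and with distinct slopes. By the Cauchy--Schwarz inequality, two of them satisfy
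\[
|\mathcal Q(\omega_1)\cap\mathcal Q(\omega_2)|\geq\tfrac12P^{2-30\eta}.
\]
For each element of this intersection, \eqref{eq:transport} gives
\[
(r_1-r_2)u_0\equiv\ell(t_2-t_1)\pmod{\ell'}.
\]
The non-zero integer $Q_1Q_2(r_1-r_2)$ has $O(\LL)$ prime factors. Discard the $O(\LL P^{1+18\eta})$ elements in which $\ell$ or $\ell'$ divides it. The others satisfy $u_0\equiv\ell\xi\pmod{\ell'}$, where
\[
\xi=\frac{t_2-t_1}{r_1-r_2}.
\]
They involve at least $P^{2-49\eta}$ pairs $(\ell,\ell')$, and neither $\ell$ nor $\ell'$ divides the denominator $q$ of $\xi$.

Put $w=(x,\,\xi\bmod1,\,x(\alpha-\xi))$. Then $\pi(w)=z$, and the orbit of $w$ has $q,|\tau|\leq X^A$ with $A$ absolute. The rational coordinate of $\ell'^{-1}\ell w$ is $(\ell\xi-u_0)/\ell'$. Hence, for each of our pairs,
\[
\pi(\ell'^{-1}\ell w)=z[\ell,\ell',u_0]\in F.
\]

Let $\widetilde E$ be the set of $v\in\WW$ with $q,|\tau|\leq X^A$ and $b(\pi(v))\leq P^{1+4\eta}$, such that $\pi(\ell'^{-1}v)\in F$ for at least $P^{1-50\eta}$ primes $\ell'\nmid q$. We have shown that $\ell w\in\widetilde E$ for at least $P^{1-50\eta}$ primes $\ell\nmid q$. As $z\in F'$ was arbitrary,
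\begin{equation}\label{eq:lifted}
\big|\{w\in\pi^{-1}(F):\ \VV\one_{\widetilde E}(w)\geq P^{1-50\eta}\}\big|\geq P^{-25\eta}|F|.
\end{equation}

\medskip\noindent\emph{Step 5: the family of orbits.}
The points $v\in\widetilde E$ above $y=(x,\alpha)$ have the form $(x,\,\xi\bmod1,\,x(\alpha-\xi))$, with distinct rationals $\xi$ of height $X^{O(1)}$. Here
\[
\pi(\ell'^{-1}v)=\big(\ell'x,\,(\alpha-u)/\ell'\big),\qquad u\equiv\xi\pmod{\ell'}.
\]
So each $v$ accounts for at least $P^{1-50\eta}$ of the pairs counted by $b(y)$. Two different $v$ share $O(\LL)$ pairs, because their rationals are congruent modulo $O(\LL)$ primes. Thus any $s\leq P^{1/2}$ such points account for at least $\frac12sP^{1-50\eta}$ pairs. Since $b(y)\leq P^{1+4\eta}$, there are at most $2P^{50\eta-1}b(y)$ points in all. Integrating over $y$ gives
\[
|\widetilde E|\leq2P^{50\eta}|F|.
\]

For fixed $\xi$ and $\tau$, the conditions defining $\widetilde E$ change $X^{O(1)}$ times as $x$ varies, because $F$ and $b$ are $X^{O(1)}$-simple. So Lemma \ref{le:mix} applies. It shows that $|(\VV-\MM)\one_{\widetilde E}|>\frac12P^{1-50\eta}$ only on a set of measure $O(P^{-2/11+150\eta}|F|)$. By \eqref{eq:lifted}, we have $\MM\one_{\widetilde E}\geq\frac12P^{1-50\eta}$ on a subset of $\pi^{-1}(F)$ of measure at least $P^{-26\eta}|F|$. Every point of this subset lies on an orbit with
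\[
\frac1{\varphi(q)}\sum_{\substack{k\bmod q\\(k,q)=1}}\int_0^\infty\one_{\widetilde E}(x,k/q,\tau)\,\frac{dx}x\geq\tfrac14P^{-50\eta}.
\]
Let $\OO$ be the family of all such orbits. Then $\int_FM_\OO\geq P^{-26\eta}|F|$, and
\[
\operatorname{size}(\OO)\leq4P^{50\eta}|\widetilde E|\leq8P^{100\eta}|F|.
\]
Since $\kappa=200\eta$, the proposition follows.
\end{proof}

\section{Proof of Proposition \ref{prop:B}}

We first show that the orbits of a small family rarely meet in $\ZZ$. This is a version of the usual overlap estimate in metric Diophantine approximation.

\begin{lemma}\label{le:overlap}
For every measurable family $\OO$ of orbits and every $Y>0$,
\[
\int_Y^\infty\!\!\int_0^1M_\OO(M_\OO-1)\,d\alpha\,dx\leq\frac2Y\Big(\sum_qq|\OO_q|\Big)^2.
\]
\end{lemma}

\begin{proof}
Two distinct points with the same image under $\pi$ have the form $(x,\xi,\tau)$ and $(x,\xi-\beta,\tau')$, where $\beta\in\mathbb Q\setminus\{0\}$ and $\tau'=\tau+\beta x$. For fixed $\xi,\beta,\tau$, change variables from $x$ to $\tau'$. Then $dx/x=d\tau'/|\tau'-\tau|$, and $x\geq Y$ forces $|\beta|\leq|\tau'-\tau|/Y$.

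Suppose that $\xi$ and $\xi-\beta$ have denominators $q$ and $q'$. Then $\beta$ is a non-zero multiple of $1/[q,q']$, and each $\beta$ allows at most $(q,q')$ values of $\xi\in\mathbb Q/\mathbb Z$. So there are at most $2qq'|\tau'-\tau|/Y$ pairs $(\xi,\beta)$. Now integrate over $\tau\in\OO_q$ and $\tau'\in\OO_{q'}$, and sum over $q$ and $q'$.
\end{proof}

The next lemma uses cancellation in $\lambda$ to bound the average of $f$ along an orbit.

\begin{lemma}\label{le:mean}
Under the hypotheses of Proposition \ref{prop:B}, let $g$ be the restriction of $\MM(f\circ\pi)$ to $Y\leq x\leq2Y$. Then $|g|\leq\sqrt h$ on the orbits with $X^{0.502}<q\leq X^A$. The integral of $|g|^2$ over all orbits with $q\leq X^{0.502}$ is at most $hYP^{-5\kappa}$.
\end{lemma}

\begin{proof}
Let $c_q(n)=\sum_{k\mid(q,n)}k\mu(q/k)$ be the Ramanujan sum. Substituting $u=xv/n$ in the definition of $\MM$ gives
\[
g(x,\xi,\tau)=\frac x{\varphi(q)}\int_1^{1+\delta}R_q(xv)e(v\tau)\,dv,\qquad
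R_q(y)=\sum_{y/(2P)\leq n\leq y/P}\frac{\lambda(n)\nu(n)c_q(n)}{n\log(y/n)}.
\]
Expand $c_q$ and $\nu$, and write $n=[k,d]n'$. With $y'=y/(2P[k,d])$ we obtain
\[
|R_q(y)|\leq\sum_{k\mid q}\sum_{d\in\mathcal D}\frac{(k,d)}d\,\Big|\sum_{y'\leq n'\leq2y'}\frac{\lambda(n')}{n'\log(2Py'/n')}\Big|.
\]
The innermost sum is $O(\min(1,y'^{-1/10}))$ by \eqref{eq:liouville} and partial summation. For $q\leq X^A$ the divisor bound gives $\sum_{k\mid q}\sum_{d\leq X}(k,d)/d\leq X^{o(1)}$. Hence $|g|\leq hX^{o(1)}/q$, and the first assertion follows because $h\leq X$.

If $q\leq X^{0.502}$ and $y\geq Y$, then $y'\gg X^{0.003}$, so $|R_q(y)|\leq X^{-0.0003+o(1)}$. By Plancherel's theorem in $\tau$, the integral in the second assertion is at most
\[
\sum_{q\leq X^{0.502}}\varphi(q)\int_Y^{2Y}\frac{\delta x^2}{\varphi(q)^2}X^{-0.0006+o(1)}\,\frac{dx}x\leq hYX^{-0.0005}\leq hYP^{-5\kappa}.\qedhere
\]
\end{proof}

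\begin{proof}[Proof of Proposition \ref{prop:B}]
Take $c_2=\min(c_1/8,\kappa)$. Put $T=\UU f$ on $[Y,2Y]\times\mathbb T$, and assume that $\EE:=\EE(T,Y,V)>B^{-1}$. We replace $f$ by zero outside $Y/(2P)\leq x\leq2Y/P$, which changes neither $T$ nor Lemma \ref{le:mean}. The hypotheses on $\nu$ give $|f|,|T|\leq X^2$ and
\begin{equation}\label{eq:parseval}
\|f\|^2\ll hY/P^2,\qquad\int_0^1|T(x,\alpha)|^2\,d\alpha\leq3h(\LL P^{1/3})^2\leq Ph.
\end{equation}

For $U\in2^{\mathbb Z}$ let $E_U=\{U<|f|\leq2U\}$ and $N_U=\UU\one_{E_U}$. Suppose that $W<|T(z)|\leq2W$, with $W\in\{V,2V,4V,\dots\}$. Then $W\leq\sum_U2UN_U(z)$. The levels $U<W/(4P)$ contribute at most $W/2$, and there are $O(\LL)$ other non-empty levels. So some $U$ has $UN_U(z)\geq W/\LL^2$. Let $U(z)$ be the largest such $U$.

There are $O(\LL^2)$ possible pairs $(W,U(z))$. Hence we can fix $W$ and $U$ so that the set
\[
F=\{z\in[Y,2Y]\times\mathbb T:\ W<|T(z)|\leq2W,\ U(z)=U\}
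\]
satisfies
\begin{equation}\label{eq:mass}
W^2|F|\gg\LL^{-2}\EE\,hY.
\end{equation}
As $x$ varies, $f(x,\cdot)$ and $T(x,\cdot)$ change $O(X)$ times, and they are trigonometric polynomials of degree $O(X)$. Their level sets are therefore $O(X^2)$-simple, and $F$ is $X^4$-simple. By \eqref{eq:parseval} the fibres of $F$ have measure at most $P^{-10}$. Put $E=E_U$ and $K=\lceil W/(\LL^2U)\rceil$, so that $\UU\one_E\geq K$ on $F$.

Suppose first that $U\geq WP^{-2\kappa}$. Lemma \ref{le:sieve} gives
\[
K|F|\leq\langle\one_E,\UU^*\one_F\rangle\ll\LL^{1/2}P|E|^{1/2}|F|^{1/2}.
\]
Hence
\[
W^2|F|\ll\LL^5P^2U^2|E|\leq\LL^5P^2\int|f|^2\,\one_{|f|>VP^{-2\kappa}}.
\]
Together with \eqref{eq:mass}, this proves the proposition in this case.

It remains to show that $U<WP^{-2\kappa}$ is impossible. In that case $K\geq P^\kappa$. By \eqref{eq:parseval} and \eqref{eq:mass},
\begin{equation}\label{eq:compare}
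hY\leq B^4W^2|F|,\qquad\|f\|^2\leq B^4W^2|F|/P^2.
\end{equation}
Therefore $|F|\geq X^{-4}$ and $|E|\leq\|f\|^2/U^2\leq B^8(K/P)^2|F|$. Proposition \ref{prop:A}, with $B^8$ in place of $B$, provides a family $\OO$. Write $M=M_\OO$. Since $q/\varphi(q)\ll\LL$ and $|F|\leq YP^{-10}$, Lemma \ref{le:overlap} gives
\begin{equation}\label{eq:overlap}
\int_{x\geq Y/(2P)}M(M-1)\ll\LL^2P^{1+2\kappa}|F|^2/Y\ll P^{-8}|F|.
\end{equation}

For a function $g$ on $\ZZ$, let $\widetilde g$ equal $g\circ\pi$ on the orbits of $\OO$ and zero elsewhere. Let $\widetilde F$ be the part of $\pi^{-1}(F)$ lying on these orbits, so that
\begin{equation}\label{eq:big}
|\widetilde F|\geq P^{-\kappa}|F|.
\end{equation}
Let $U_0$ be the least power of $2$ with $U_0\geq WP^{-2\kappa}$, and write $f=f_1+f_2$ with $f_1=f\one_{|f|\leq U_0}$. The maximality of $U(z)$ gives $\UU f_2\ll W/\LL$ on $F$. On an orbit of $\OO$, the $O(\LL)$ primes dividing $q$ contribute $O(\LL U_0)=o(W)$ to $\UU f_1$. Hence $|\VV\widetilde f_1|>W/2$ on $\widetilde F$. Now
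\[
\VV\widetilde f_1=(\VV-\MM)\widetilde f_1-\MM\widetilde f_2+\MM\widetilde f,
\]
and we estimate the three terms in turn.

Since $M\leq1+M(M-1)$, the bounds \eqref{eq:compare} and \eqref{eq:overlap} give
\[
\|\widetilde f_1\|^2=\int M|f_1|^2\ll B^4W^2|F|/P^2.
\]
The variation of $\widetilde f_1$ in $x$ is $X^{O(1)}$, because $|\tau|\leq X^A$ and the level sets of $f$ are $O(X^2)$-simple. So Lemma \ref{le:mix} yields
\[
\|(\VV-\MM)\widetilde f_1\|^2\ll B^4P^{-2/11}W^2|F|.
\]
Next, $M\leq1+\sqrt{M(M-1)}$, and so
\[
\int|\MM\widetilde f_2|\leq P\int M|f_2|\ll P\Big(\frac{\|f\|^2}{U_0}+\|f\|P^{-4}|F|^{1/2}\Big)\ll B^4P^{-1+2\kappa}W|F|.
\]
Finally, apply Lemma \ref{le:mean}. On the part of $\widetilde F$ with $q>X^{0.502}$ we have $|\MM\widetilde f|\leq\sqrt h<W/6$. Over the remaining part, the integral of $|\MM\widetilde f|^2$ is at most $B^4P^{-5\kappa}W^2|F|$, by \eqref{eq:compare}.

At each point of $\widetilde F$ one of the three terms exceeds $W/6$ in absolute value. Markov's inequality therefore gives $|\widetilde F|\ll B^4P^{-5\kappa}|F|$. As $B\leq P^{\kappa/10}$, this contradicts \eqref{eq:big}.
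\end{proof}

\end{document}
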